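\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Prob}{Prob}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
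\title{Pointwise Bound for $\ell$-torsion in Class Groups:\\ Extensions of Unbounded Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every integer $\ell>1$ we prove a power saving for $\ell$-torsion in class groups that is uniform in the degree. A number field of degree $n$ and absolute discriminant $D$ has at most $C^nD^{1/2-1/(\ell(\ell+1))+\epsilon}$ ideal classes killed by $\ell$, where $C$ depends only on $\ell$ and $\epsilon$. In particular, one non-trivial bound, with one exponent and one implied constant, holds simultaneously for all nilpotent Galois extensions of $\Q$ of bounded class, whatever the order of the Galois group. The analytic input is the recently established zero-free half-plane for Dedekind zeta functions.
\end{abstract}

\noindent\textbf{Key words.} $\ell$-torsion conjecture, nilpotent extension, root discriminant, larger sieve

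\section{Introduction}
We study how the known bounds towards the following conjecture \cite{BS96,Duk98,Zha05} depend on the Galois group and on the degree.

\begin{conjecture}[$\ell$-torsion Conjecture]\label{conj}
Let $\ell>1$ be an integer. Every number field $K$ of degree $n$ satisfies $|\Cl_K[\ell]|=O_{n,\ell,\epsilon}(\Disc(K)^{\epsilon})$.
\end{conjecture}

Progress is measured against the \emph{trivial bound} that comes from the class number formula. With the dependence on the degree displayed, it reads
\begin{equation}\label{eqn:trivial}
|\Cl_K[\ell]|\le C(\epsilon)^n\Disc(K)^{1/2+\epsilon}.
\end{equation}
A bound is \emph{non-trivial} if it lowers the exponent $1/2$ by a fixed amount, the \emph{saving}.

We first recall what is known for fixed $n$. Genus theory settles Conjecture \ref{conj} for $\ell$-extensions \cite{KW}. Non-trivial bounds were obtained for $\ell=2$ in every degree \cite{BSTTTZ}, and for $\ell=3$ in degree at most $4$ \cite{Pie05,HV06,EV07,CK}. Ellenberg and Venkatesh \cite{EV07} obtained the saving $\frac{1}{2\ell(n-1)}$ for all $\ell$ and $n$ under GRH. Without GRH, Heath-Brown \cite{HB} treated some families of quadratic and cubic fields, and Lemke Oliver and Zaman \cite{LOZ} saved a power of a logarithm for all fields. Wang found the first Galois groups for which a non-trivial bound holds unconditionally for every $\ell$, beginning with elementary abelian groups \cite{Wang1} and continuing as follows.

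\begin{theorem}[Wang \cite{Wang2}]\label{thm:wang}
Let $G$ be a nilpotent group none of whose Sylow subgroups is cyclic or generalized quaternion, and let $\ell>1$. There is $\delta(G,\ell)>0$ such that $|\Cl_K[\ell]|=O_{G,\ell,\epsilon}(\Disc(K)^{1/2-\delta(G,\ell)+\epsilon})$ for every Galois extension $K/\Q$ with group $G$.
\end{theorem}

In 2026 the quasi-Riemann hypothesis was proved for Dirichlet $L$-functions \cite{OpenAI} and then for all Dedekind zeta functions \cite{CT,Liu}. Frei, Sofos and Widmer \cite{FSW} showed that it can replace GRH in the argument of \cite{EV07}. The saving $\frac1{2\ell(n-1)}$ is therefore now available for every field, and the restrictions on $G$ in Theorem \ref{thm:wang} are no longer needed.

Both of these savings tend to $0$ as the degree grows. The factor $\Disc(K)^{1/(2\ell(n-1))}$ saved in \cite{EV07,FSW} is smaller than the root discriminant $\rd(K)=\Disc(K)^{1/n}$, so these results give no non-trivial bound for a family such as the abelian extensions of $\Q$. Our main theorem removes the dependence on the group and the degree, except for a factor of the kind already present in (\ref{eqn:trivial}).

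\begin{theorem}\label{thm:main}
Given an integer $\ell>1$ and $\epsilon>0$, there is $C=C(\ell,\epsilon)$ such that every number field $K$ satisfies
$$|\Cl_K[\ell]|\le C^{[K:\Q]}\,\Disc(K)^{\frac12-\frac1{\ell(\ell+1)}+\epsilon}.$$
Consequently there is $r_0=r_0(\ell,\epsilon)$ such that $|\Cl_K[\ell]|\le\Disc(K)^{\frac12-\frac1{\ell(\ell+1)}+\epsilon}$ whenever $\rd(K)\ge r_0$.
\end{theorem}

\begin{remark}
The zero-free half-plane of \cite{CT,Liu} is quoted as Theorem \ref{thm:QRH}. We use it once, to count prime ideals of $K$. The proofs need no other recent result.
\end{remark}

For nilpotent extensions of bounded class, and more generally for solvable extensions of bounded derived length, it follows that neither the saving nor the implied constant needs to depend on $G$.

\begin{corollary}\label{cor:solvable}
Fix a number field $k$ and integers $\ell>1$ and $c\ge1$. For every finite solvable group $G$ of derived length at most $c$ and every Galois extension $K/k$ with group $G$,
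$$|\Cl_K[\ell]|=O_{k,c,\ell,\epsilon}\big(\Disc(K)^{\frac12-\frac1{\ell(\ell+1)}+\epsilon}\big).$$
\end{corollary}

For example, a single non-trivial bound covers all cyclotomic fields and all their subfields. If we allow a larger loss in the degree, a simpler form of the argument gives a larger saving. For fixed $n$ it agrees with the saving of \cite{EV07,FSW} when $n=2$ and exceeds it when $n\ge3$.

\begin{theorem}\label{thm:second}
Given an integer $\ell>1$ and $\epsilon>0$, there is $C=C(\ell,\epsilon)$ such that every number field $K$ of degree $n$ satisfies $|\Cl_K[\ell]|\le n^{Cn}\Disc(K)^{\frac12-\frac1{2\ell}+\epsilon}$.
\end{theorem}

Theorem \ref{thm:second} is useful only when $\rd(K)$ exceeds a large power of $n$, which never happens for cyclotomic fields. The point of Theorem \ref{thm:main} is that it assumes no relation between $\rd(K)$ and $n$.

We start from the same observation as \cite{EV07}: if $\Cl_K[\ell]$ is large, then $K$ has many elements of small height that generate $\ell$-th powers of ideals. As in \cite{HB}, we allow these ideals to be composite. In \cite{EV07} a single such element contradicts a lower bound for heights, and this is where the factor $1/(n-1)$ enters. We use many elements at once. Their sums and products fill a box with more lattice points than the discriminant allows, much as in Castelnuovo's bound for the genus of a curve. There are two steps.
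\begin{itemize}
\item We enlarge the allowed denominator by $\fp^\ell$, for one random prime $\fp$ at a time. An entropy argument, combined with the counting behind Gallagher's larger sieve \cite{Gal}, shows that small elements with a pole of order $\ell$ at $\fp$ usually have many different leading coefficients. This is Lemma \ref{lem:leading}.
\item We pass from leading coefficients to full polar parts. Multiplying by the rational prime $p$ below $\fp$ would do this, but at the cost $p^n$, which is too large. Instead we use a \emph{carry}: since $\Z/p^2\Z\to\Z/p\Z$ does not split, any small set of representatives modulo $\fp$ produces a small uniformizer. This is Lemma \ref{lem:carry}. The same feature of $\Z/p^2\Z$ underlies sum-product theorems for prime power moduli \cite{Bou08}.
\end{itemize}

In section \ref{sec:EV} we set up the geometry of numbers, the pigeonhole argument and the supply of primes, uniformly in the degree. In section \ref{sec:polar} we carry out the two steps above. In section \ref{sec:proof} we prove the theorems and say what remains open.

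\section{Notations}
\noindent
$K$: a number field other than $\Q$, with ring of integers $O_K$\\
$n$, $D$: the degree of $K$ and $\Disc(K)$, the absolute value of its discriminant; Minkowski's bound gives $D\ge3$ and $n\le2\ln D$\\
$h$, $R$: the class number and the regulator of $K$\\
$\ell$: an integer greater than $1$, not necessarily prime\\
$V$: the quantity $hR/|\Cl_K[\ell]|$\\
$\Nm$: the absolute norm\\
$O_\fp$, $v_\fp$: the localization of $O_K$ at a prime ideal $\fp$, and its valuation\\
$\|\alpha\|$: the Euclidean norm on $K\otimes\R$ with $\|\alpha\|^2=\sum_\sigma|\sigma\alpha|^2$, where $\sigma$ runs over the $n$ embeddings $K\to\mathbb{C}$\\
$\cL(\fa,t)$: the set of $\alpha\in\fa^{-1}$ with $|\sigma\alpha|\le t$ for all $\sigma$, where $\fa$ is a nonzero integral ideal\\
$\Prob$, $\E$: probability and expectation

\section{Ellenberg-Venkatesh in Unbounded Degree}\label{sec:EV}
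By the following lemma, our task is to bound $V$ from below.

\begin{lemma}\label{lem:hR}
For $0<\epsilon<1$ we have $hR\le(3/\epsilon)^nD^{1/2+\epsilon}$.
\end{lemma}
\begin{proof}
Louboutin \cite{Lou} proves that the residue of $\zeta_K$ at $1$ is at most $\big(\frac{e\ln D}{2(n-1)}\big)^{n-1}$. Since $x^m\le(m/(e\epsilon))^me^{\epsilon x}$ for $x,m>0$, the residue is at most $\epsilon^{-n}D^\epsilon$. The field $K$ has at most $3^n$ roots of unity, by Lemma \ref{lem:packing} below. Now apply the class number formula.
\end{proof}

\subsection{Lattice Points}
A fractional ideal $\fa$ is a lattice in $K\otimes\R$ of covolume $\sqrt D\Nm\fa$. By the inequality of arithmetic and geometric means, its nonzero elements satisfy
\begin{equation}\label{eqn:amgm}
\|\alpha\|\ge\sqrt n\,(\Nm\fa)^{1/n}.
\end{equation}
In particular the next lemma applies to $O_K$.

\begin{lemma}\label{lem:packing}
Let $\Lambda\subset\R^n$ be a lattice whose nonzero vectors have length at least $\sqrt n$. Then at most $(2r+1)^n$ vectors of $\Lambda$ have length at most $r\sqrt n$, and $\sum_{x\in\Lambda}e^{-\pi\|x\|^2}\le2$.
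\end{lemma}
\begin{proof}
The open balls of radius $\sqrt n/2$ about the lattice points are disjoint, and comparing volumes gives the first claim. Grouping the nonzero vectors by the integer part $j$ of $\|x\|/\sqrt n$, we see that the sum is at most $1+\sum_{j\ge1}\big((2j+3)e^{-\pi j^2}\big)^n\le2$.
\end{proof}

\begin{definition}[Polar Parts]
For a prime ideal $\fp$, a nonzero integral ideal $\fb$ and $s\ge1$, let $S_s(\fp,\fb)$ be the number of cosets of $\fb^{-\ell}$ that meet $\cL((\fp\fb)^\ell,s)$. Thus $1\le S_s(\fp,\fb)\le(\Nm\fp)^\ell$.
\end{definition}

The discriminant is bounded by the total shortage of polar parts along a chain of ideals. The proof uses the theta function version of Riemann--Roch, as in \cite{GS}.

\begin{lemma}[Discriminant Lemma]\label{lem:disc}
Let $\fp_1,\dots,\fp_J$ be prime ideals, not necessarily distinct, and put $\fb_j=\fp_1\cdots\fp_j$ and $\fb_0=O_K$. If $\Nm\fb_J\ge D$ and $s\ge1$, then
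$$\frac12\ln D\le\sum_{j=1}^J\ln\frac{(\Nm\fp_j)^\ell}{S_s(\fp_j,\fb_{j-1})}+n\ln(s\sqrt J)+4n.$$
\end{lemma}
\begin{proof}
Put $u=s\sqrt J$, and write $\theta(X)=\sum_{\alpha\in X}e^{-\pi\|\alpha\|^2/u^2}$ for $X\subset K$. For a fractional ideal $\Lambda$ and $\beta\in K$, pairing $\alpha$ with $-\alpha$ gives
$$\theta(\beta+\Lambda)=e^{-\pi\|\beta\|^2/u^2}\sum_{\alpha\in\Lambda}e^{-\pi\|\alpha\|^2/u^2}\cosh\big(2\pi\langle\alpha,\beta\rangle/u^2\big)\ge e^{-\pi\|\beta\|^2/u^2}\theta(\Lambda).$$
Every $\beta\in\cL(\fb_j^\ell,s)$ has $\|\beta\|^2/u^2\le n/J$. Summing over the cosets of $\fb_{j-1}^{-\ell}$ that contain such a $\beta$, we get $\theta(\fb_j^{-\ell})\ge e^{-\pi n/J}S_s(\fp_j,\fb_{j-1})\,\theta(\fb_{j-1}^{-\ell})$. As $\theta(O_K)\ge1$,
$$\theta(\fb_J^{-\ell})\ge e^{-\pi n}\prod_{j=1}^JS_s(\fp_j,\fb_{j-1}).$$
On the other hand, let $\mathfrak d$ be the different. Poisson summation gives
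$$\theta(\fb_J^{-\ell})=\frac{u^n(\Nm\fb_J)^\ell}{\sqrt D}\sum_{\beta\in\fb_J^\ell\mathfrak d^{-1}}e^{-\pi u^2\|\beta\|^2}.$$
Since $u\ge1$ and $\Nm(\fb_J^\ell\mathfrak d^{-1})\ge1$, the last sum is at most $2$ by (\ref{eqn:amgm}) and Lemma \ref{lem:packing}. Comparing the two estimates and using $\pi n+\ln2\le4n$ proves the lemma.
\end{proof}

\subsection{Coloring the Ideals}
The next lemma is the pigeonhole argument of \cite{EV07} in the Arakelov class group, with its dependence on $n$ made explicit.

\begin{lemma}\label{lem:color}
One can assign to every nonzero integral ideal $\fa$ a color and an element $\gamma_\fa\in K^\times$ so that:
\begin{enumerate}
\item for $X\ge1$, the ideals of norm at most $X$ receive at most $26^n\,V\,(1+\ell\ln X)$ colors;
\item if $\fa$ and $\fb$ have the same color, then $\gamma_\fa/\gamma_\fb$ generates $(\fa/\fb)^\ell$ and lies in $\cL(\fb^\ell,21)$.
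\end{enumerate}
\end{lemma}
\begin{proof}
Let $v$ run over the infinite places, with local degrees $n_v$ and usual absolute values $|\cdot|_v$. Let $W=\{(x_v):\sum_vn_vx_v=0\}$, equipped with the sup norm, and let $r=\dim W$. Define $\lambda:K^\times\to W$ by $\lambda(\gamma)_v=\ln|\gamma|_v-\frac1n\ln|\Nm\gamma|$. In the torus $W/\lambda(O_K^\times)$ choose a maximal set of points at mutual distance greater than $1$, and lift it to a set $\Omega\subset W$.

We claim that $|\Omega|\le26^nR$. This is clear if $r=0$. Otherwise omit one place and use Lebesgue measure in the remaining coordinates $z_v=n_vx_v$, so that the torus has volume $R$. Let $U\subset W$ be the closed ball of radius $1/2$ about $0$. Cut the cube $[0,1/2]^r$ into $r$ slabs, on each of which $\sum z_v$ varies by at most $1/2$. Each slab has a translate inside $U$, so $U$ has volume at least $2^{-r}/r\ge4^{-n}$. Two points of $U$ with the same image in the torus differ by $\lambda(\xi)$ for a unit $\xi\in\cL(O_K,e)$. By Lemma \ref{lem:packing} there are at most $(2e+1)^n$ such units. Hence the image of $U$ has volume at least $(4(2e+1))^{-n}\ge26^{-n}$. Its translates by the points of $\Omega$ are disjoint, which proves the claim.

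Fix one ideal in each of the $h/|\Cl_K[\ell]|$ classes that are $\ell$-th powers. Given $\fa$, write $\fa^\ell=\gamma_\fa\fc$ with $\fc$ one of the fixed ideals. By the maximality of $\Omega$, we can multiply $\gamma_\fa$ by a unit so that $\lambda(\gamma_\fa)$ is within distance $1$ of some $\omega\in\Omega$. Give $\fa$ the color $(\fc,\omega,\lfloor\ell\ln\Nm\fa\rfloor)$. The first assertion follows.

If $\fa$ and $\fb$ have the same color, then $\alpha=\gamma_\fa/\gamma_\fb$ generates $(\fa/\fb)^\ell\subset\fb^{-\ell}$. Moreover $\lambda(\alpha)$ has norm at most $2$ and $\ln|\Nm\alpha|<1$. Thus $|\sigma\alpha|\le e^3<21$ for every $\sigma$.
\end{proof}

\subsection{Small Primes}
We quote the following result. Liu obtains it with $31/32$ replaced by a number smaller than $7/8$, but any absolute constant below $1$ would be enough for us.

\begin{theorem}[{\cite[Theorem 1.1]{CT}, \cite[Main theorem]{Liu}}]\label{thm:QRH}
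For every number field $K$, the Dedekind zeta function $\zeta_K(s)$ has no zero with $\operatorname{Re}s>31/32$.
\end{theorem}

Call a prime ideal $\fp$ \emph{simple} if its ramification index and its residue degree over $\Q$ both equal $1$. In that case $p=\Nm\fp$ is a prime number and $v_\fp(p)=1$.

\begin{lemma}\label{lem:primes}
There is an absolute constant $c_0$ with the following property. Suppose that $0<\eta\le1$, $y\ge c_0(\ln D)^{32}$ and $\eta\ln y\ge3$. Let $\cP$ be the set of simple primes with $y\le\Nm\fp\le y^{1+\eta}$. Then there is a probability measure $\mu$ on $\cP$ such that
\begin{equation}\label{eqn:mu}
\mu(\fp)\le\frac{4}{\eta\Nm\fp}\qquad\text{for all }\fp\in\cP.
\end{equation}
\end{lemma}
\begin{proof}
Fix a smooth function $w\ge0$ supported in $[1,2]$, whose Mellin transform $\tilde w(s)=\int_0^\infty w(t)t^{s-1}dt$ satisfies $\tilde w(0)=1$. Let $\Lambda_K$ be the von Mangoldt function of $K$. For $x\ge2$ put
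$$T(x)=\sum_\fa\frac{\Lambda_K(\fa)}{\Nm\fa}\,w\Big(\frac{\Nm\fa}{x}\Big)=-\frac1{2\pi i}\int_{(2)}\frac{\zeta_K'}{\zeta_K}(s)\,\tilde w(s-1)\,x^{s-1}ds.$$
We move the contour to $\operatorname{Re}s=-1/2$. The number of non-trivial zeros with imaginary part in $[t,t+1]$ and the size of $\zeta_K'/\zeta_K(-1/2+it)$ are both $O(\ln D+n\ln(|t|+2))$, with an absolute implied constant \cite{LO}. The zero at $s=0$ has order less than $n$. Since $\tilde w$ decays rapidly and $n\le2\ln D$, Theorem \ref{thm:QRH} gives $T(x)=1+O(x^{-1/32}\ln D)$.

The ideals whose norm is not a prime number contribute $O(nx^{-1/2})$ to $T(x)$, and the primes dividing the different contribute $O(x^{-1}\ln D)$. So if $c_0$ is large enough, the simple primes contribute at least $3/4$ for every $x\ge y$. Integrating against $dx/x$ over $[y,y^{1+\eta}/2]$ gives
$$Z:=\sum_{\fp\in\cP}\frac{\ln\Nm\fp}{\Nm\fp}\ge\frac34(\eta\ln y-\ln2)\ge\frac\eta2\ln y.$$
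Take $\mu(\fp)=\ln\Nm\fp/(Z\Nm\fp)$ and use $\ln\Nm\fp\le2\ln y$.
\end{proof}

\section{Polar Parts at a Random Prime}\label{sec:polar}
In this section we fix real numbers $\eta$, $y$ and a positive integer $J$ with
\begin{equation}\label{eqn:parameters}
0<\eta\le1,\qquad y\ge c_0(\ln D)^{32},\qquad\eta\ln y\ge3,\qquad y^J\ge D.
\end{equation}
Take $\cP$ and $\mu$ from Lemma \ref{lem:primes}. Let $\fp_0,\fp_1,\dots,\fp_J$ be independent random primes with law $\mu$, and put $\fb_j=\fp_1\cdots\fp_j$. Let $M$ be the number of colors received by the ideals of norm at most $y^{2J}$. By Lemma \ref{lem:color},
\begin{equation}\label{eqn:M}
1\le M\le26^n\,V\,(1+2\ell J\ln y).
\end{equation}
The pairs $(\fp_{j+1},\fb_j)$ and $(\fp_0,\fb_j)$ have the same law. Taking expectations in Lemma \ref{lem:disc} therefore gives, for every $s\ge1$,
\begin{equation}\label{eqn:master}
\frac12\ln D\le\E\sum_{j=0}^{J-1}\Delta_j+n\ln(s\sqrt J)+4n,\qquad\text{where }\ \Delta_j:=\ln\frac{(\Nm\fp_0)^\ell}{S_s(\fp_0,\fb_j)}.
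\end{equation}
Our goal is to bound the sum in terms of $M$.

\subsection{Leading Coefficients}
We begin with a form of the larger sieve.

\begin{lemma}\label{lem:sieve}
Let $\fb$ be an integral ideal of norm at most $y^{2J}$, and let $X\subset\cL(\fb^\ell,21)$ be nonempty. For $\fp\in\cP$, let $\nu(\fp)\ge1/|X|$ be the proportion of pairs $(\alpha,\alpha')\in X^2$ with $\alpha-\alpha'\in\fp\fb^{-\ell}$. Then $X$ meets at least $1/\nu(\fp)$ cosets of $\fp\fb^{-\ell}$, and
$$\sum_{\fp\in\cP}\Big(\nu(\fp)-\frac1{|X|}\Big)\le6\ell J.$$
\end{lemma}
\begin{proof}
The first claim is the Cauchy--Schwarz inequality. If $\alpha\ne\alpha'$, then $(\alpha-\alpha')\fb^\ell$ is a nonzero integral ideal of norm at most $42^ny^{2\ell J}$. Since $n\le2\ln D\le2J\ln y$, this norm is at most $y^{8J+2\ell J}\le y^{6\ell J}$. So at most $6\ell J$ primes of $\cP$ divide the ideal. Averaging over the pairs gives the second claim.
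\end{proof}

Let $m(\fp,\fb)$ be the number of cosets of $\fp\,(\fp\fb)^{-\ell}$ that meet $\cL((\fp\fb)^\ell,21)$. This is the number of leading coefficients at $\fp$ that occur, including zero. Put
$$\delta_j:=\ln\frac{\Nm\fp_0}{m(\fp_0,\fb_j)},\qquad\text{so that }\ 0\le\delta_j\le\ln\Nm\fp_0.$$

\begin{lemma}[Leading Coefficient Lemma]\label{lem:leading}
We have $\displaystyle\E\sum_{j=0}^{J-1}\delta_j\le\ln M+J\ln(28\ell J/\eta)$.
\end{lemma}
\begin{proof}
Let $\chi$ be the color of $\fb_J$. For $1\le j\le J$, let $\mathcal F_j$ denote the data $(\chi,\fp_{j+1},\dots,\fp_J)$, and let $\mu_j$ be the conditional law of $\fp_j$ given $\mathcal F_j$. The product $\prod_j\mu_j(\fp_j)$ is the conditional probability of the observed sequence given $\chi$. It equals $q(\chi)^{-1}\prod_j\mu(\fp_j)$, where $q(\chi)$ is the probability of the observed color. Since $\chi$ takes at most $M$ values,
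\begin{equation}\label{eqn:chain}
\sum_{j=1}^J\E\ln\frac{\mu_j(\fp_j)}{\mu(\fp_j)}=\E\ln\frac1{q(\chi)}\le\ln M.
\end{equation}

Now fix $j$ and condition on $\mathcal F_j$. Put $\ft=\fp_{j+1}\cdots\fp_J$, and let $\mathcal A$ be the set of values that $\fb_j$ takes with positive conditional probability. All the ideals $\fa\ft$ with $\fa\in\mathcal A$ have color $\chi$. By Lemma \ref{lem:color},
$$X=\{\gamma_{\fa\ft}/\gamma_{\fb_j\ft}:\fa\in\mathcal A\}$$
is a subset of $\cL(\fb_j^\ell,21)$. Its elements generate the distinct ideals $(\fa/\fb_j)^\ell$, so $|X|=|\mathcal A|$. Let $\nu$ be the function attached to $X$ and $\fb_j$ in Lemma \ref{lem:sieve}. For $\fa,\fa'\in\mathcal A$ we have
$$\frac{\gamma_{\fa\ft}-\gamma_{\fa'\ft}}{\gamma_{\fb_j\ft}}\,\fb_j^\ell=\Big(1-\frac{\gamma_{\fa'\ft}}{\gamma_{\fa\ft}}\Big)\fa^\ell,$$
and the right side does not involve $\fb_j$. Hence the function $\nu$ depends only on $\mathcal F_j$.

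Each prime in the support of $\mu_j$ divides a member of $\mathcal A$, so this support has at most $J|\mathcal A|$ elements. Jensen's inequality and Lemma \ref{lem:sieve} give
\begin{equation}\label{eqn:jensen}
\E\Big(\ln\frac{\nu(\fp_j)}{\mu_j(\fp_j)}\ \Big|\ \mathcal F_j\Big)\le\ln\sum_{\fp:\ \mu_j(\fp)>0}\nu(\fp)\le\ln(J+6\ell J)\le\ln(7\ell J).
\end{equation}
Lemma \ref{lem:sieve} also gives $m(\fp_j,\fb_{j-1})\ge1/\nu(\fp_j)$. Therefore
$$\ln\frac{\Nm\fp_j}{m(\fp_j,\fb_{j-1})}\le\ln\frac{\nu(\fp_j)}{\mu_j(\fp_j)}+\ln\frac{\mu_j(\fp_j)}{\mu(\fp_j)}+\ln\big(\mu(\fp_j)\Nm\fp_j\big).$$
The left side has the same law as $\delta_{j-1}$. Take expectations, sum over $j$, and bound the three terms by (\ref{eqn:jensen}), (\ref{eqn:chain}) and (\ref{eqn:mu}).
\end{proof}

\subsection{Carries}
\begin{definition}[Full Ideal]
Let $\fp$ be a simple prime and let $t\ge1$. An integral ideal $\fa$ is \emph{$t$-full at $\fp$} if $\fp\nmid\fa$ and the reduction map $\cL(\fa,t)\to O_\fp/\fp O_\fp$ is surjective.
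\end{definition}

Each full ideal in the denominator supplies one more $\fp$-adic digit of the polar part.

\begin{lemma}[Carry Lemma]\label{lem:carry}
Let $\fp$ be a simple prime of norm $p$, and let $\fb$ be an integral ideal with $m(\fp,\fb)\ge2$. Let $0\le k\le\ell-1$, and suppose that $\fw_1^\ell,\dots,\fw_k^\ell$ are $t$-full at $\fp$. Then for $s=21\ell(3t)^{\ell-1}$,
$$S_s(\fp,\fb\fw_1\cdots\fw_k)\ge p^k\,m(\fp,\fb).$$
\end{lemma}
\begin{proof}
For each $i$ choose a set $A_i=\{a_{i,0},\dots,a_{i,p-1}\}\subset\cL(\fw_i^\ell,t)$ with $a_{i,r}\equiv r$ modulo $\fp O_\fp$, and put $a_{i,p}=a_{i,0}$. The $p$ elements
$$a_{i,r}+1-a_{i,r+1}\qquad(0\le r<p)$$
lie in $\fp O_\fp$, and their sum is $p$. Since $v_\fp(p)=1$, one of them has valuation exactly $1$. Call it $\pi_i$. It lies in $\cL(\fw_i^\ell,3t)$.

Let $X\subset\cL((\fp\fb)^\ell,21)$ contain one element from each coset counted by $m(\fp,\fb)$, and put $v_0=-\ell\,v_\fp(\fp\fb)$. The difference of two distinct elements of $X$ has valuation exactly $v_0$. As $|X|\ge2$, some $x_0\in X$ also has valuation exactly $v_0$. For $a_i\in A_i$ and $x\in X$ consider
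$$x_0\sum_{i=1}^k\pi_1\cdots\pi_{i-1}a_i\ +\ \pi_1\cdots\pi_k\,x.$$
Each of the $k+1$ terms is an element of $X$ multiplied by at most one element from each $\cL(\fw_i^\ell,3t)$. So this sum lies in $\cL((\fp\fb\fw_1\cdots\fw_k)^\ell,s)$.

If two tuples $(a_1,\dots,a_k,x)$ first differ in position $i\le k+1$, then the difference of the corresponding sums has valuation $v_0+i-1<v_0+\ell$. Every element of $(\fb\fw_1\cdots\fw_k)^{-\ell}$ has valuation at least $v_0+\ell$. Hence the $p^k|X|$ sums lie in distinct cosets of this ideal.
\end{proof}

\section{$\ell$-torsion in Class Groups of Extensions of Unbounded Degree}\label{sec:proof}
\subsection{Proof of the Main Theorem}
Since $|\Cl_K[\ell]|=hR/V$, the first assertion of Theorem \ref{thm:main} follows from Lemma \ref{lem:hR} and the next theorem, after rescaling $\epsilon$. The second assertion follows from the first, because $C^n\le D^\epsilon$ once $\rd(K)\ge C^{1/\epsilon}$.

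\begin{theorem}\label{thm:V}
Given $\ell>1$ and $0<\epsilon<1$, there is $C=C(\ell,\epsilon)$ such that $V\ge C^{-n}D^{\frac1{\ell(\ell+1)}-\epsilon}$ for every $K$.
\end{theorem}
\begin{proof}
All implied constants in this proof depend only on $\ell$ and $\epsilon$. Only finitely many fields have bounded discriminant, so we may assume that $D$ is large in terms of $\ell$ and $\epsilon$. We choose
$$\eta=\epsilon,\qquad J=\lceil8\ell^2/\epsilon\rceil,\qquad y=D^{1/J}.$$
Then (\ref{eqn:parameters}) holds, and we use the notation of section \ref{sec:polar}. Put also
$$Q=\lceil25\ell J^3/\epsilon\rceil,\qquad t=42Q,\qquad s=21\ell(3t)^{\ell-1},\qquad N=\Big\lceil\frac{\ln M}{\ln y}\Big\rceil+3.$$
The numbers $J$, $Q$, $t$ and $s$ are $O(1)$. By a \emph{window} we mean a product $\fw=\fp_{i+1}\cdots\fp_{i+N}$ with $0\le i\le J-N$. There are at most $J$ windows, and none if $N>J$. Call the outcome \emph{good} if $\fp_0\nmid\fb_J$ and $\fw^\ell$ is $t$-full at $\fp_0$ for every window $\fw$.

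\medskip
\textbf{Step 1: the outcome is good with probability at least $1-2/J$.}
By (\ref{eqn:mu}), we have $\Prob(\fp_0\mid\fb_J)=O(1/y)$. Suppose that $N\le J$ and fix the position of a window $\fw$. It equals any given ideal with probability at most
$$N!\,\Big(\frac4{\epsilon y}\Big)^N=O(y^{-N})=O\Big(\frac1{My^3}\Big).$$
There are at most $M$ possible colors for $\fw$. So with probability $1-O(1/y)$, at least $y^2$ integral ideals have the same color as $\fw$. In that case $X=\cL(\fw^\ell,21)$ has at least $y^2$ elements, by Lemma \ref{lem:color}.

Condition on such a value of $\fw$, and let $\nu$ be attached to $X$ as in Lemma \ref{lem:sieve}. The prime $\fp_0$ is independent of $\fw$. By (\ref{eqn:mu}) and Lemma \ref{lem:sieve},
$$\sum_{\fp\in\cP}\mu(\fp)\,\nu(\fp)\Nm\fp\le\frac{y^2}{|X|}+\frac4\epsilon\cdot6\ell J\le\frac{25\ell J}\epsilon\le\frac Q{J^2}.$$
Write $p=\Nm\fp_0$. By Markov's inequality, $\nu(\fp_0)\le Q/p$ with probability at least $1-J^{-2}$. If this holds and $\fp_0\nmid\fw$, then the image of $X$ in $O_{\fp_0}/\fp_0O_{\fp_0}=\Z/p\Z$ has $a\ge p/Q$ elements. As $p\ge y\ge2Q$, we have $a-1\ge p/(2Q)$. By the Cauchy--Davenport theorem, the sums of $2Q$ elements of $X$ cover at least $\min\{p,2Q(a-1)+1\}=p$ residues. These sums lie in $\cL(\fw^\ell,t)$, so $\fw^\ell$ is $t$-full at $\fp_0$.

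Summing over the windows, the outcome fails to be good with probability at most $1/J+O(1/y)\le2/J$.

\medskip
\textbf{Step 2: for a good outcome,}
\begin{equation}\label{eqn:good}
\sum_{j=0}^{J-1}\Delta_j\le\ell\sum_{j=0}^{J-1}\delta_j+\frac{\ell(\ell-1)}2\,N\ln p.
\end{equation}
Since $\fp_0\nmid\fb_J$, the number $m(\fp_0,\fb_j)$ is nondecreasing in $j$. Let $\tau$ be the least $j<J$ for which it is at least $2$, with $\tau=J$ if there is none. For $j<\tau$ we have $\delta_j=\ln p$, and so $\Delta_j\le\ell\ln p=\ell\delta_j$.

For $\tau\le j<J$ put
$$k=\min\{\ell-1,\lfloor(j-\tau)/N\rfloor\},\qquad i=j-kN\ge\tau.$$
Then $\fb_j$ is the product of $\fb_i$ and $k$ windows. Lemma \ref{lem:carry} gives $S_s(\fp_0,\fb_j)\ge p^km(\fp_0,\fb_i)$, that is,
$$\Delta_j\le\delta_i+(\ell-1-k)\ln p.$$
The pair $(i,k)$ determines $j$, so each $i\ge\tau$ occurs for at most $\ell$ values of $j$. Each $k\le\ell-2$ occurs for at most $N$ values of $j$, and $\sum_{k=0}^{\ell-2}(\ell-1-k)=\ell(\ell-1)/2$. This proves (\ref{eqn:good}).

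\medskip
\textbf{Step 3: conclusion.}
We always have $\sum_j\Delta_j\le2\ell J\ln y$. By Step 1, the outcomes that are not good contribute at most $4\ell\ln y$ to $\E\sum_j\Delta_j$. We also have $N\ln p\le(1+\epsilon)(\ln M+4\ln y)$. Since the $\delta_j$ are nonnegative, Step 2 and Lemma \ref{lem:leading} give
\begin{align*}
\E\sum_{j=0}^{J-1}\Delta_j&\le\ell\ln M+(1+\epsilon)\frac{\ell(\ell-1)}2(\ln M+4\ln y)+4\ell\ln y+O(1)\\
&\le(1+\epsilon)\frac{\ell(\ell+1)}2\ln M+4\ell^2\ln y+O(1).
\end{align*}
By the choice of $J$ we have $4\ell^2\ln y\le\frac\epsilon2\ln D$. Substituting into (\ref{eqn:master}), we find
$$\ln M\ge\frac{1-\epsilon}{1+\epsilon}\cdot\frac{\ln D}{\ell(\ell+1)}-O(n)\ge\Big(\frac1{\ell(\ell+1)}-\frac\epsilon3\Big)\ln D-O(n).$$
Finally (\ref{eqn:M}) gives $\ln V\ge\ln M-n\ln26-\ln(1+2\ell\ln D)$, and the theorem follows.
\end{proof}

For Theorem \ref{thm:second} we use much smaller primes, and rational integers take the place of the windows.

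\begin{proof}[Proof of Theorem \ref{thm:second}]
The case $K=\Q$ is trivial. By Lemma \ref{lem:hR} and $n\ge2$, it suffices to prove $V\ge n^{-Cn}D^{1/(2\ell)-\epsilon}$. Implied constants depend only on $\ell$ and $\epsilon$. Choose $A\ge\max\{32,2/\epsilon\}$ with $120^A\ge c_0$, and put
$$\eta=1,\qquad y=(60\ell\ln D)^A,\qquad J=\lceil\ln D/\ln y\rceil,\qquad t=y^2,\qquad s=21\ell(3t)^{\ell-1}.$$
Then (\ref{eqn:parameters}) holds. Since $J\le2\ln D$, we have $28\ell J\le y^{1/A}$, and hence $J\ln(28\ell J)\le(\ln D+\ln y)/A$.

The integers $0,1,\dots,\Nm\fp_0-1$ show that $O_K$ is $t$-full at $\fp_0$. If $m(\fp_0,\fb_j)\ge2$, then Lemma \ref{lem:carry} with $k=\ell-1$ and all $\fw_i=O_K$ gives $\Delta_j\le\delta_j$. If $m(\fp_0,\fb_j)=1$, then $\Delta_j\le\ell\ln\Nm\fp_0=\ell\delta_j$. So $\Delta_j\le\ell\delta_j$ in both cases. Now (\ref{eqn:master}), Lemma \ref{lem:leading} and (\ref{eqn:M}) give
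$$\frac12\ln D\le\ell\ln V+\frac\ell A\ln D+O(n\ln y).$$
Here $\ln y=O(\ln(3\ln D))$. For any $\kappa>0$, the inequality $\ln x\le x$ at $x=\kappa(\ln D)/n$ gives $n\ln(3\ln D)\le n\ln(3n/\kappa)+\kappa\ln D$. Taking $\kappa$ small in terms of $\ell$ and $\epsilon$, we obtain $\ln V\ge(\frac1{2\ell}-\epsilon)\ln D-O(n\ln n)$.
\end{proof}

\subsection{Discussion on Small Root Discriminants}
The factor $C^n$ in Theorem \ref{thm:main} matters only for fields of bounded root discriminant. In bounded derived length there are finitely many of these.

\begin{proof}[Proof of Corollary \ref{cor:solvable}]
Leshin \cite{Les} proves that for fixed $k$, $c$ and $r_0$, only finitely many Galois extensions $K/k$ have solvable Galois group of derived length at most $c$ and satisfy $\rd(K)<r_0$. Take $r_0$ from Theorem \ref{thm:main}, and absorb these fields into the implied constant.
\end{proof}

Infinite $p$-class field towers show that this finiteness fails for nilpotent groups of unbounded class. Even so, we save a power of the discriminant over the product $hR$ from which (\ref{eqn:trivial}) is derived, with no condition on the field.

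\begin{corollary}\label{cor:all}
For every $\ell>1$ there is $\delta=\delta(\ell)>0$ such that $|\Cl_K[\ell]|=O_\ell(hR\,D^{-\delta})$ for all number fields $K$.
\end{corollary}
\begin{proof}
By Zimmert's regulator bound \cite{Zim}, there are absolute constants $c_1,c_2>0$ with $V\ge R\ge c_1e^{c_2n}$. By Theorem \ref{thm:V}, we also have $V\ge C^{-n}D^{1/(2\ell(\ell+1))}$ for some $C=C(\ell)>1$. Put $a=c_2/(c_2+\ln C)$. Multiply the first inequality raised to the power $1-a$ by the second raised to the power $a$. The exponentials in $n$ cancel, and we get $V\ge c_1^{1-a}D^{a/(2\ell(\ell+1))}$.
\end{proof}

\subsection{On the Saving}
The natural common strengthening of Theorems \ref{thm:main} and \ref{thm:second} is
$$|\Cl_K[\ell]|\le C(\ell,\epsilon)^n\,D^{\frac12-\frac1{2\ell}+\epsilon}.$$
Theorem \ref{thm:second} gives this when $\rd(K)$ exceeds a large power of $n$. We have not been able to prove it in general. The loss in Theorem \ref{thm:main} is the second term of (\ref{eqn:good}), which arises because each digit of a polar part uses up a whole window. Lemma \ref{lem:carry} cannot do better from fullness alone: if every $A_i$ reduces modulo $\fp^\ell$ to $\{0,1,\dots,p-1\}$, then sums of boundedly many $k$-fold products occupy only $O(p^k)$ classes. To improve the saving by this method, one would need to control the elements $\gamma_\fa/\gamma_\fb$ modulo $\fp^\ell$, and not only modulo $\fp$.

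For families of bounded root discriminant below $r_0$, we prove only Corollary \ref{cor:all}, and not a bound of the form $D^{1/2-\delta}$. Conjecture \ref{conj} itself remains open.

\begin{thebibliography}{BSTTTZ}

\bibitem[BSTTTZ]{BSTTTZ} M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman and Y.~Zhao, \emph{Bounds on 2-torsion in class groups of number fields and integral points on elliptic curves}, J. Amer. Math. Soc. 33 (2020).

\bibitem[Bou08]{Bou08} J.~Bourgain, \emph{The sum-product theorem in $\Z_q$ with $q$ arbitrary}, J. Anal. Math. 106 (2008).

\bibitem[BS96]{BS96} A.~Brumer and J.~H.~Silverman, \emph{The number of elliptic curves over $\Q$ with conductor $N$}, Manuscripta Math. 91 (1996).

\bibitem[CK25]{CK} S.~Chan and P.~Koymans, \emph{A new pointwise bound for 3-torsion of class groups}, arXiv:2505.00611.

\bibitem[CT26]{CT} Cureton and Thorner, \emph{Report: A quasi-Riemann hypothesis for Dedekind zeta functions}, Axiom Math preprint, hexagon:2610.00200v2 (2026).

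\bibitem[Duk98]{Duk98} W.~Duke, \emph{Bounds for arithmetic multiplicities}, Proceedings of the ICM, Vol.~II (Berlin, 1998).

\bibitem[EV07]{EV07} J.~S.~Ellenberg and A.~Venkatesh, \emph{Reflection principles and bounds for class group torsion}, Int. Math. Res. Not. (2007).

\bibitem[FSW26]{FSW} C.~Frei, E.~Sofos and M.~Widmer, \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem[Gal71]{Gal} P.~X.~Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971).

\bibitem[GS00]{GS} G.~van der Geer and R.~Schoof, \emph{Effectivity of Arakelov divisors and the theta divisor of a number field}, Selecta Math. 6 (2000).

\bibitem[HB24]{HB} D.~R.~Heath-Brown, \emph{$\ell$-torsion in class groups via Dirichlet series}, preprint (2024).

\bibitem[HV06]{HV06} H.~A.~Helfgott and A.~Venkatesh, \emph{Integral points on elliptic curves and 3-torsion in class groups}, J. Amer. Math. Soc. 19 (2006).

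\bibitem[KW20]{KW} J.~Kl\"uners and J.~Wang, \emph{$\ell$-torsion bounds for the class group of number fields with an $\ell$-group as Galois group}, arXiv:2003.12161.

\bibitem[LO77]{LO} J.~C.~Lagarias and A.~M.~Odlyzko, \emph{Effective versions of the Chebotarev density theorem}, in Algebraic Number Fields, Academic Press, 1977.

\bibitem[LOZ25]{LOZ} R.~J.~Lemke Oliver and A.~Zaman, \emph{Improving the trivial bound for $\ell$-torsion in class groups}, arXiv:2502.03464.

\bibitem[Les11]{Les} J.~Leshin, \emph{Solvable number field extensions of bounded root discriminant}, arXiv:1111.5651.

\bibitem[Liu26]{Liu} B.~Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem[Lou00]{Lou} S.~Louboutin, \emph{Explicit bounds for residues of Dedekind zeta functions, values of $L$-functions at $s=1$, and relative class numbers}, J. Number Theory 85 (2000).

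\bibitem[Ope26]{OpenAI} OpenAI, \emph{The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\operatorname{Re}s>7/8$}, preprint (2026).

\bibitem[Pie05]{Pie05} L.~B.~Pierce, \emph{The 3-part of class numbers of quadratic fields}, J. London Math. Soc. 71 (2005).

\bibitem[Wan20a]{Wang1} J.~Wang, \emph{Pointwise bound for $\ell$-torsion in class groups: elementary abelian extensions}, arXiv:2001.03077.

\bibitem[Wan20b]{Wang2} J.~Wang, \emph{Pointwise bound for $\ell$-torsion in class groups II: nilpotent extensions}, arXiv:2006.10295.

\bibitem[Zha05]{Zha05} S.-W.~Zhang, \emph{Equidistribution of CM-points on quaternion Shimura varieties}, Int. Math. Res. Not. (2005).

\bibitem[Zim81]{Zim} R.~Zimmert, \emph{Ideale kleiner Norm in Idealklassen und eine Regulatorabsch\"atzung}, Invent. Math. 62 (1981).

\end{thebibliography}
\end{document}
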